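\documentclass[10pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}

\newcommand\C{{\mathbb C}}
\newcommand\F{{\mathbb F}}
\newcommand\K{{\mathbb K}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\cL{{\mathcal L}}
\newcommand\al{\alpha}
\newcommand\la{\lambda}
\newcommand\om{\omega}
\newcommand\s{{\sigma}}
\newcommand\ov{\overline}
\DeclareMathOperator{\IG}{IG}
\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\HH}{\mathrm{H}}
\DeclareMathOperator{\pos}{pos}

\begin{document}

\title[Separated descents on isotropic flag varieties]
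{A Littlewood--Richardson rule for separated descents on isotropic
flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Take two Schubert classes on a symplectic or orthogonal flag variety,
and suppose that the descents of one lie weakly to the left of the
descents of the other. We prove a positive rule for their product.
Each structure constant is a sum of lattice indices, taken over the
tropical solutions of an explicit system of linear equations. The rule
applies to every product in the cohomology of every isotropic
Grassmannian, and so it multiplies the theta and eta polynomials of
Buch, Kresch, and Tamvakis.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Fix a complex vector space with a symplectic or orthogonal form, and
let $X$ be a variety of isotropic flags in it. The structure constants
of $\HH^*(X,\Z)$ in the Schubert basis are nonnegative, because each
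one counts the points common to three Schubert varieties in general
position. When $X$ is a Grassmannian, Buch, Kresch, and Tamvakis proved
Pieri rules \cite{BKT2} and Giambelli formulas \cite{BKT3,BKT4,BKT5}
for its classical and quantum cohomology. These results determine the
structure constants, but only after much cancellation. What they leave
open is a Littlewood--Richardson rule, meaning a formula with no
negative terms. We prove such a rule for the cohomology of all
isotropic Grassmannians, and more generally for any two Schubert
classes with separated descents on a complete flag variety of type B,
C, or D.

Positive rules are known for maximal isotropic Grassmannians
\cite{St,P}, for Grassmannians of isotropic planes \cite{SY}, and for
the coefficients of minuscule classes \cite{CP}. In type A, products
with separated descents were treated by Kogan \cite{Ko} when one factor
is a Schur polynomial, and in general by Huang \cite{H} and by Knutson
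and Zinn-Justin \cite{KZ}. Three formulas for arbitrary products in
type A have just appeared. Spink and Tewari \cite{SpT} obtain a sum of
squares with positive rational weights from Kostant's harmonic forms,
which exist in every Lie type. Lam \cite{L} counts the rows in a basis
of a matrix over $\F_2$. Hodges and Yin \cite{HY} sort the points of a
generic triple intersection by the valuations of their Deodhar
parameters, and show that the number of points of each sort is the
absolute value of a determinant.

Our rule is of this last kind. Let $u$ and $v$ be signed permutations
such that, for some $k$, there is no descent of $u$ after position $k$
and no descent of $v$ before position $k$. Both may have a descent at
$k$. Given a third element $w$, we write down a system of linear
equations in $N$ unknowns, where $N$ is the number of positive roots,
whose coefficients depend on parameters $t_1,\ldots,t_d$. A {\em label}
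is a list of independent vectors $a_1,\ldots,a_d\in\Q^N$, regarded as
the degrees of the parameters, for which no equation has a unique term
of highest degree. We prove in types C and D that
\[
c_{u,v}^w=\sum_{a}\,
\bigl[\,\Z^N+\Z a_1+\cdots+\Z a_d:\Z^N\,\bigr],
\]
summed over all labels. Type B differs from type C by a power of two.
The precise statements, which cover a larger family of products, are
Theorems \ref{mainthm} and \ref{septhm}. Theorem \ref{grassthm} gives
the case of Grassmannians, and with it the three point Gromov--Witten
invariants of the maximal ones.

The plan of the proof is due to Hodges and Yin, including the idea that
the degrees of the parameters are independent because a certain tensor
has full rank. Their counting argument rests on the fact that the
matrices carrying one flag to another form an open subset of a linear
space, and this is false for isometries. Our main observation is that
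it becomes true again, in suitable coordinates, when the descents are
separated (Lemma \ref{linear}). We also derive the tensor identity by
an argument with galleries that does not depend on the Lie type.

Two limitations should be stated. Hodges and Yin recognize their labels
in polynomial time, which places the type A constants in
$\#\mathrm{P}$. Our labels have polynomial size, but we do not prove
that they can be recognized in polynomial time. Nor do we obtain a rule
for the quantum terms on a non-maximal isotropic Grassmannian.

\section{Preliminary Results}
\label{prelims}

\subsection{}
\label{groups}
Let $n\geq 2$ and let $V$ be a vector space with ordered basis
$e_{-n},\ldots,e_{-1},e_1,\ldots,e_n$. We write a vector of $V$ as a
pair $(x,y)$ of columns in $\C^n$, whose $i$th entries are the
coefficients of $e_{-i}$ and $e_i$, respectively. Fix a sign
$\epsilon=\pm1$ and give $V$ the form
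\[
\langle (x,y),(x',y')\rangle = x^Ty'-\epsilon\,y^Tx'.
\]
Let $G$ be the identity component of its isometry group. Thus
$G=\Sp_{2n}$ if $\epsilon=1$ and $G=\SO_{2n}$ if $\epsilon=-1$. Let
$T$, $B$, and $B^-$ be the subgroups of diagonal, upper triangular, and
lower triangular elements, and let $U$ be the unipotent radical of $B$.
Set $N=\dim U$.

The Weyl group $W$ consists of the signed permutations
$w=(w(1),\ldots,w(n))$, with an even number of negative entries when
$G=\SO_{2n}$. Its simple reflections are the transpositions
$s_i=(i,i+1)$ for $1\leq i<n$, together with $s_0=(-1,2,\ldots,n)$ for
$\Sp_{2n}$ or $s_0=(-2,-1,3,\ldots,n)$ for $\SO_{2n}$. We say that $w$
has a {\em descent} at $i$ if $\ell(ws_i)<\ell(w)$. For $i\geq 1$ this
means that $w(i)>w(i+1)$. The longest element of $W$ is denoted $w_0$.

For each simple root $\al_i$ choose a corresponding homomorphism
$\varphi_i:\SL_2\to G$, and put
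\[
\chi_i(z)=\varphi_i\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad
\dot s_i=\varphi_i\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
R_i(t)=\varphi_i\begin{pmatrix}t&0\\1&t^{-1}\end{pmatrix}.
\]
Note that $R_i(t)=\chi_i(t)\,\dot s_i\,\chi_i(t^{-1})$. Multiplying the
$\dot s_i$ along a reduced word gives a representative $\dot w$ of each
$w\in W$.

An element $g\in U$ is given by a lower unitriangular $n\times n$
matrix $b$ and an $n\times n$ matrix $q$ with $q^T=\epsilon q$,
according to the rule
\begin{equation}
\label{action}
g(x',y')=(x,y)\quad\Longleftrightarrow\quad
y'=b^Ty\ \text{ and }\ x=bx'+qy.
\end{equation}
We denote the free entries of $q$ and $b$ by $z_1,\ldots,z_N$, in the
order
\[
q_{11},\ q_{12},\ q_{22},\ q_{13},\ q_{23},\ q_{33},\ \ldots,\ q_{nn},
\quad b_{21},\ b_{31},\ b_{32},\ b_{41},\ \ldots,\ b_{n,n-1},
\]
where the $q_{ii}$ are omitted if $\epsilon=-1$. Each $z_j$ belongs to
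a positive root, and $g$ is the product, in this order, of the root
subgroup elements with parameters $z_j$. Whenever a positive root is
the sum of two others, it lies between them in the list. By \cite{Pa},
the list therefore comes from a reduced word $(i_1,\ldots,i_N)$ for
$w_0$. It follows that
\begin{equation}
\label{factor}
g\dot w_0=\chi_{i_1}(z'_1)\,\dot s_{i_1}\cdots
\chi_{i_N}(z'_N)\,\dot s_{i_N},
\end{equation}
where each $z_j'$ is a nonzero constant multiple of $z_j$.

\subsection{}
\label{setup}
For $w\in W$, let $X_w^\circ=B\dot wB/B$, let $X_w$ be its closure, and
let $X^w$ be the closure of $B^-\dot wB/B$. The Schubert class
$\s_w=[X^w]$ lies in $\HH^{2\ell(w)}(G/B,\Z)$, and we write
\[
\s_u\,\s_v=\sum_w c_{u,v}^w\,\s_w.
\]

Fix an integer $k$ with $0\leq k<n$. Let $W_k\subset W$ be the subgroup
which fixes each of $k+1,\ldots,n$, and let $P=BW_kB$. Then $G/P$
parametrizes flags of isotropic subspaces of dimensions
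$1,2,\ldots,n-k$. Let $W^k$ be the set of elements which are shortest
in their cosets in $W/W_k$. It contains every element with no descent
at any $i<k$.

For the rest of \S\ref{prelims} we fix $u,w\in W$ and $v\in W^k$ such
that
\begin{equation}
\label{balanced}
\ell(u)+\ell(v)=\ell(w),\qquad u\leq w,\qquad v\leq w.
\end{equation}
If (\ref{balanced}) fails, then $c_{u,v}^w=0$. Let $\ov w$ be the
shortest element of $wW_k$, so that $v\leq\ov w$, and set
$d=\ell(\ov w)$. Choose a reduced word for $w$ whose first $d$ letters
form a word for $\ov w$.

In the word for $w$, mark the rightmost reduced subword for $u$.
Replace each marked letter $i$ by $\dot s_i$ and each unmarked letter
$i$ by $R_i(t)$, using a new variable $t$ every time, and call the
product $M$. Define $M'$ in the same way from $v$ and the word for
$\ov w$, again with new variables. The total number of variables is
\[
(\ell(w)-\ell(u))+(d-\ell(v))=d,
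\]
and we name them $t_1,\ldots,t_d$.

Marsh and Rietsch \cite[Lemma 3.5 and Proposition 5.2]{MR} proved the
following two facts. First, if $u'$ is the product of the marked
letters which precede a given letter $i$, then $u's_i>u'$. Second, the
point $MB$ defines an isomorphism from a torus onto a dense open subset
of the irreducible variety $X_w^\circ\cap X^u$. (They use lower
unitriangular factors in place of the $R_i(t)$. Moving the diagonal
parts of the $R_i(t)$ to the right end of $M$ converts our parameters
into theirs by an invertible monomial substitution.) The same
statements hold for $M'$ and $X_{\ov w}^\circ\cap X^v$.

Over the field $\C(t)=\C(t_1,\ldots,t_d)$, consider the variety
\[
\Lambda=\{\,g\in U\ |\ gM'P=MP\,\}.
\]
The points $MP$ and $M'P$ lie in the same $d$-dimensional $U$-orbit on
$G/P$. Hence $\Lambda$ is a coset of a connected subgroup of $U$ of
dimension $N-d$. Let $\F$ be its function field. This field is
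generated by the $t_i$ and the $z_j$, and it has transcendence degree
$N$ over $\C$.

\begin{prop}
\label{degree}
If $z_1,\ldots,z_N\in\F$ are algebraically independent over $\C$, then
$c_{u,v}^w=[\F:\C(z_1,\ldots,z_N)]$. Otherwise $c_{u,v}^w=0$.
\end{prop}
\begin{proof}
Let $Z$ be the variety of pairs $(p,g)\in (X_w^\circ\cap X^u)\times U$
with $g^{-1}p\in X^v$. There is a $B$-equivariant map
$\rho:X_w^\circ\to X_{\ov w}^\circ$ such that $p$ and $\rho(p)$ have
the same image in $G/P$. Since $v\in W^k$, the variety $X^v$ is a union
of fibers of $G/B\to G/P$. Therefore $Z$ consists of the triples
\[
(p,p',g)\in (X_w^\circ\cap X^u)\times(X_{\ov w}^\circ\cap X^v)\times U
\quad\text{with}\quad gp'=\rho(p).
\]
The orbit map $U\to X_{\ov w}^\circ$ has a section, so $Z$ is a trivial
bundle of affine spaces over the product of the first two factors. Thus
$Z$ is irreducible, with function field $\F$.

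Any general triple of flags is $G$-conjugate to one of the form
$(B,\dot w_0B,g\dot w_0B)$ with $g\in U$. By Kleiman's theorem
\cite{Kl}, for general $g\in U$ the intersection
$X_w\cap X^u\cap gX^v$ consists of $c_{u,v}^w$ points, all in
$X_w^\circ$. These points form the fiber of $Z\to U$ over $g$, and the
result follows.
\end{proof}

\subsection{}
\label{galleries}
Let $\Gamma$ be an ordered $\Q$-vector space. A {\em degree function}
on a field $\K\supset\C$ is a homomorphism $\deg:\K^*\to\Gamma$ which
vanishes on $\C^*$ and satisfies
$\deg(f+f')\leq\max(\deg f,\deg f')$, where $\deg 0=-\infty$. In other
words, it is the negative of a valuation. In this subsection $\K$ is
algebraically closed and carries a degree function, and all groups are
taken over $\K$ unless otherwise indicated.

Let $Y$ be the cocharacter lattice of $T$. Each $\tau\in T$ has a
degree in $\Gamma\otimes Y$. A $W$-invariant inner product on
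$Y\otimes\Q$ extends to a pairing on $\Gamma\otimes Y$ with values in
$\Gamma\otimes_\Q\Gamma$, given by
\[
(a\otimes\la,\ a'\otimes\la')=(\la,\la')\ a\otimes a'.
\]
This pairing is $W$-invariant but not symmetric. Every $g\in G$ lies in
$U\tau\dot xU$ for a unique $\tau\in T$ and $x\in W$, and we define
\[
\pos(g)=x,\qquad h(g)=\deg\tau,\qquad h^*(g)=x^{-1}h(g)=-h(g^{-1}).
\]
These do not change when $g$ is multiplied on either side by an element
of $T(\C)U$.

Let $C_i=U\dot s_iT(\C)U$, a set which is closed under inverses. A
{\em right step} is a pair $(g,g')$ with $g'\in gC_i$ for some $i$, and
a {\em left step} is a pair with $g'\in C_ig$. To right and left steps,
respectively, we attach the tensors
\begin{align*}
\theta(g,g')&=\bigl(h(g')-h(g),\ h(g')+h(g)\bigr),\\
\theta^*(g,g')&=\bigl(h^*(g')+h^*(g),\ h^*(g')-h^*(g)\bigr).
\end{align*}
Both change sign when the step is reversed. We call a step
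{\em stationary} if $\pos(g')=\pos(g)$.

Consider a right step $(g,g\kappa)$ with $\kappa\in C_i$. Write
$g\in U\tau\dot x\,\eta$ with $\eta\in U$, and write
\begin{equation}
\label{zeta}
\eta\kappa\in\chi_i(\zeta)\,\dot s_i\,T(\C)U\qquad
\text{with }\zeta\in\K.
\end{equation}
If $x\al_i>0$ or $\zeta=0$, then $\pos(g\kappa)=xs_i$ and
$h(g\kappa)=h(g)$. Otherwise a calculation in $\SL_2$ shows that the
step is stationary, and that
\[
h(g\kappa)=h(g)+\deg\zeta\otimes x\al_i^\vee.
\]
In the latter case we call $\deg\zeta$ the {\em increment} of the step.
We conclude that $\theta$ vanishes on a step which is not stationary,
while on a stationary step it is a simple tensor whose first factor is
the increment. Taking inverses, we see that $\theta^*$ vanishes on a
left step which is not stationary. Multiplying a right step on the left
by an element of $B$ changes neither the two positions nor the
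increment.

The next lemma is a tropical form of the Steinberg relation. Its
antisymmetric part is analogous to the identities in $K_2$ for
configurations of flags in \cite{FG}.

\begin{lemma}
\label{square}
Let $g\in G$, $\kappa\in C_i$, and $\kappa'\in C_j$, and set
$g_{\mu\nu}=\kappa^\mu g\,(\kappa')^\nu$ for $\mu,\nu\in\{0,1\}$. Then
\begin{equation}
\label{cell}
\theta(g_{10},g_{11})-\theta(g_{00},g_{01})=
\theta^*(g_{01},g_{11})-\theta^*(g_{00},g_{10}).
\end{equation}
\end{lemma}
\begin{proof}
Let $P_i$ and $P_j$ be the minimal parabolic subgroups for $\al_i$ and
$\al_j$, and let $x$ be the shortest element of $W$ such that
$g\in P_i\dot xP_j$. We move the unipotent radicals of $P_i$ and $P_j$,
and the factors in $T(\C)$, to the outside and discard them. This
allows us to assume that
\[
g_{\mu\nu}=\varphi_i(A_\mu)\,\tau\dot x\,\varphi_j(A'_\nu),
\]
where $\tau\in T$, and the matrices $A_1A_0^{-1}$ and $(A'_0)^{-1}A'_1$
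in $\SL_2$ have their lower left entries in $\C^*$.

Suppose first that $x\al_j\neq\al_i$, so that
$\ell(s_ixs_j)=\ell(x)+2$. Write
\[
\varphi_i(A_\mu)\in U\dot y_\mu\tau_\mu U,\qquad
\varphi_j(A'_\nu)\in U\tau'_\nu\dot y'_\nu U,
\]
with $y_\mu\in\{1,s_i\}$, $y'_\nu\in\{1,s_j\}$, and
$\tau_\mu,\tau_\nu'\in T$. Since the lengths add, $g_{\mu\nu}$ lies in
$U\dot y_\mu\tau_\mu\tau\dot x\tau'_\nu\dot y'_\nu U$. Put
$h_{\mu\nu}=\deg\tau_\mu+\deg\tau+x\deg\tau'_\nu$. Then
\[
h(g_{\mu\nu})=y_\mu h_{\mu\nu}\qquad\text{and}\qquad
h^*(g_{\mu\nu})=(xy'_\nu)^{-1}h_{\mu\nu}.
\]
By $W$-invariance, each term of (\ref{cell}) may be computed with the
$h_{\mu\nu}$ in place of $h$ or $h^*$. We have
$h_{\mu\nu}=h_{00}+\mu D+\nu D'$ for some $D,D'\in\Gamma\otimes Y$, and
both sides of (\ref{cell}) are equal to $2(D',D)$.

Now suppose that $x\al_j=\al_i$. Write $\tau=\al_i^\vee(\la)\tau_0$
with $\la\in\K^*$ and $\al_i(\tau_0)=1$, and move $\tau_0\dot x$ to the
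right end of $g_{\mu\nu}$. This turns $\varphi_j(A_\nu')$ into the
image under $\varphi_i$ of a conjugate of $A_\nu'$ by a constant
diagonal matrix. Since $s_ix>x$ and $\deg\tau_0$ is orthogonal to
$\al_i^\vee$, the factor $\tau_0\dot x$ has no effect on any term of
(\ref{cell}). We may therefore assume that $G=\SL_2$.

Let $\la_{\mu\nu}$ be the lower left entry of $g_{\mu\nu}$, and let
$\delta_{\mu\nu}$ be its degree. The matrix $(\la_{\mu\nu})$ is
obtained from $g$ by multiplying on each side by a matrix with
determinant in $\C^*$. Hence
\begin{equation}
\label{pluecker}
\la_{00}\la_{11}-\la_{01}\la_{10}\in\C^*.
\end{equation}
A step is stationary exactly when the entries $\la_{\mu\nu}$ at both of
its ends are nonzero. If their degrees are $\delta$ and $\delta'$, then
after scaling the inner product we have
\[
\theta=(\delta'-\delta)\otimes(\delta'+\delta),\qquad
\theta^*=(\delta'+\delta)\otimes(\delta'-\delta).
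\]

If no $\la_{\mu\nu}$ vanishes, the difference of the two sides of
(\ref{cell}) is $D\otimes D'-D'\otimes D$, where
$D=\delta_{00}+\delta_{11}$ and $D'=\delta_{01}+\delta_{10}$. This is
zero, because (\ref{pluecker}) forces two of $D$, $D'$, and $0$ to be
equal. If exactly one entry vanishes, we may reverse steps and assume
that it is $\la_{00}$. Then $\delta_{01}=-\delta_{10}$, and both sides
of (\ref{cell}) equal
$(\delta_{11}-\delta_{10})\otimes(\delta_{11}+\delta_{10})$. If two
entries vanish, they lie at opposite corners, and none of the four
steps is stationary.
\end{proof}

A {\em gallery} is a sequence $\gamma=(g_0,\ldots,g_l)$ in which each
consecutive pair is a right step. We let $\theta(\gamma)$ be the sum of
the tensors of its steps, and we write $f\gamma=(fg_0,\ldots,fg_l)$ for
$f\in G$.

\begin{cor}
\label{closed}
Let $\gamma=(g_0,\ldots,g_l)$ be a gallery with $g_0B=g_lB$. For every
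$f\in G$ there is an $f'\in Bg_0^{-1}$ such that
$\theta(f\gamma)=\theta(f'\gamma)$.
\end{cor}
\begin{proof}
If $fg_0\notin B$, we may choose $i$ and $\kappa\in C_i$ such that
$\pos(\kappa fg_0)$ is shorter than $\pos(fg_0)$. Adding up
(\ref{cell}) over the steps of $f\gamma$ gives
\[
\theta(\kappa f\gamma)-\theta(f\gamma)=
\theta^*(fg_l,\kappa fg_l)-\theta^*(fg_0,\kappa fg_0).
\]
Neither of these two left steps is stationary, so the right hand side
is zero. The result follows by induction on the length of $\pos(fg_0)$.
\end{proof}

\subsection{}
From now on $\Gamma=\Q^N$, with standard basis $\om_1,\ldots,\om_N$. We
declare a vector to be positive when its last nonzero coordinate is
positive. Thus $\om_j$ is greater than every linear combination of
$\om_1,\ldots,\om_{j-1}$. The following proposition corresponds to the
independence theorem of \cite[\S 4]{HY}.

\begin{prop}
\label{indep}
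Let $\deg:\F^*\to\Gamma$ be a degree function with $\deg z_j=\om_j$ for
all $j$. Then $\deg t_1,\ldots,\deg t_d$ are linearly independent.
\end{prop}
\begin{proof}
Extend the degree function to the algebraic closure $\K$ of $\F$, and
let $g\in U(\K)$ be the element with coordinates $z_1,\ldots,z_N$. We
use three galleries. The first, $\gamma_1$, goes from $1$ to
$g\dot w_0$ by the $N$ steps $\chi_{i_j}(z_j')\dot s_{i_j}$ in
(\ref{factor}). The second, $\gamma_2=(M_0,\ldots,M_{\ell(w)})$, goes
from $1$ to $M$ through the partial products of $M$. Since $g^{-1}MB$
lies in $X^v$, the element $\pos(M^{-1}g\dot w_0)$ has length
$l\leq N-\ell(v)$. We choose a gallery $\gamma_3$ with $l$ steps from
$M$ to an element of $g\dot w_0B$.

Apply Corollary \ref{closed}, with $f=\dot w_0^{-1}$, to the gallery
which runs backwards along $\gamma_1$ and then along $\gamma_2$ and
$\gamma_3$. We obtain an element $f'\in Bfg^{-1}$. Along $f'\gamma_1$
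the length of the position falls from $N$ to $0$, and along
$f'\gamma_3$ it falls from $l$ to $0$. These two galleries therefore
have no stationary steps, and so
\begin{equation}
\label{tensor}
\theta(f\gamma_1)=
\theta(f\gamma_2)-\theta(f'\gamma_2)+\theta(f\gamma_3).
\end{equation}

We first compute the left hand side. The gallery $f\gamma_1$ starts at
position $w_0$ with $h=0$. Suppose that the position is still $w_0$
after $j-1$ steps. The Bruhat decomposition at this stage is defined
over $\C(z_1,\ldots,z_{j-1})$, so for the next step the quantity
$\zeta$ in (\ref{zeta}) differs from $z'_j$ by an element of this
field. Hence the $j$th step is stationary, with increment $\om_j$. It
follows that
\[
\theta(f\gamma_1)=\sum_{j=1}^N\om_j\otimes
\Bigl((\al_{i_j}^\vee,\al_{i_j}^\vee)\,\om_j+
2\sum_{r<j}(\al_{i_j}^\vee,\al_{i_r}^\vee)\,\om_r\Bigr),
\]
which is a tensor of rank $N$.

Next we count the stationary steps on the right hand side of
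(\ref{tensor}). Let $u_j$ be the product of the marked letters among
the first $j$ letters of the word for $w$. The matrix $R_i(t)$ is the
product of an element of the root subgroup for $-\al_i$ with
$\al_i^\vee(t)$. As $u_{j-1}\al_i>0$ when the $j$th letter is $i$, we
see by induction that $M_j\in B^-\dot u_j$. The same computation shows
that the stationary steps of $f\gamma_2$ occur at the unmarked letters,
and that the step with factor $R_i(t)$ has increment $\deg t$. The
corresponding statement holds for the partial products
$M'_0,\ldots,M'_d$ of $M'$.

The gallery $f'\gamma_2$ has the same stationary steps and increments
as $fg^{-1}\gamma_2$. The points $g^{-1}M_dB$ and $M'B$ lie in
$X_{\ov w}^\circ$ and have the same image in $G/P$, so they are equal.
The Bott--Samelson map of a reduced word is injective over the open
cell, and therefore $g^{-1}M_jB=M'_jB$ for all $j\leq d$. Both
$g^{-1}M_j$ and $M'_j$ have $h=0$, because the word is reduced. Hence
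$g^{-1}M_j\in M'_j\,T(\C)U$. The stationary steps among the first $d$
steps of $f'\gamma_2$ thus correspond to the variables of $M'$, and
their increments are the degrees of these variables.

So far we have found $d$ stationary steps, with increments
$\deg t_1,\ldots,\deg t_d$. The gallery $f'\gamma_2$ has $\ell(w)-d$
further steps. Along $f\gamma_3$ the position goes from $w_0u$ to
$w_0$, so at most $l-\ell(u)\leq N-\ell(w)$ of its steps are
stationary. The right hand side of (\ref{tensor}) is therefore a sum of
at most $N$ simple tensors. Since it has rank $N$, their first factors
are linearly independent.
\end{proof}

\section{The Rule for $\Sp_{2n}$ and $\SO_{2n}$}
\label{rule}

\subsection{}
We say that a triple $(u,v,w)$ of elements of $W$ is {\em $k$-linear}
if

\medskip
\noindent (1) $v$ lies in $W^k$; and

\medskip
\noindent (2) the negative entries among $w(k+1),\ldots,w(n)$ occur in
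decreasing order.

\medskip
\noindent No condition is placed on $u$. Fix such a triple which
satisfies (\ref{balanced}), and keep the notation of \S\ref{setup}.

The point $MP$ is a flag $\Sigma_n\subset\cdots\subset\Sigma_{k+1}$,
where $\Sigma_i$ is spanned by the columns $Me_{-n},\ldots,Me_{-i}$.
Put these columns in reduced echelon form. This gives vectors
$p_i=(x_i,y_i)$ over $\C(t)$, for $k<i\leq n$, such that
$\Sigma_i=\langle p_i,\ldots,p_n\rangle$. The last nonzero coefficient
of $p_i$ is a $1$ at $e_{-w(i)}$, and its coefficient at $e_{-w(j)}$ is
zero for $j>i$. Define $\Sigma_i'$ and $p_i'=(x_i',y_i')$ in the same
way from $M'$. Finally, set
\[
S_i=\langle\, x_j\ |\ j>i\ \text{ and }\ w(j)>w(i)\,\rangle.
\]

\begin{lemma}
\label{linear}
The variety $\Lambda$ is defined by the conditions
\begin{equation}
\label{system}
b^Ty_i=y_i'\qquad\text{and}\qquad bx_i'+qy_i-x_i\in S_i,
\qquad\text{for }k<i\leq n.
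\end{equation}
In particular, it is an affine linear subspace of codimension $d$ in
the coordinates $z_1,\ldots,z_N$.
\end{lemma}
\begin{proof}
An element $g\in U$ lies in $\Lambda$ if and only if
$gp_i'\in\Sigma_i$ for all $i>k$. Since $w$ and $\ov w$ agree after
position $k$, both $gp_i'$ and $p_i$ end with a $1$ at $e_{-w(i)}$.
Therefore $gp_i'\in\Sigma_i$ if and only if
\[
gp_i'-p_i\in\langle\, p_j\ |\ j>i\ \text{ and }\ w(j)>w(i)\,\rangle.
\]
By condition (2), every index $j$ which occurs here has $w(j)>0$, and
so $y_j=0$. The requirement is thus that $gp_i'=(x_i+\xi,\,y_i)$ for
some $\xi\in S_i$. According to (\ref{action}), this is the same as
(\ref{system}).
\end{proof}

\subsection{}
Set $z_0=1$ and $\om_0=0$. The linear forms
\begin{equation}
\label{form}
f_0z_0+f_1z_1+\cdots+f_Nz_N,\qquad f_j\in\C(t),
\end{equation}
which vanish on the solutions of (\ref{system}) make up a vector space
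of dimension $d$. A {\em circuit} is a nonzero form in this space whose
support $\{j\ |\ f_j\neq0\}$ is minimal. There are finitely many
circuits, up to scalars.

Let $a=(a_1,\ldots,a_d)$ be a sequence of linearly independent vectors
in $\Gamma=\Q^N$. Give the monomial $t_1^{r_1}\cdots t_d^{r_d}$ the
degree $\sum r_ia_i$. Distinct monomials then have distinct degrees,
and there is a unique degree function $\deg_a$ on $\C(t)$ with these
values. The degree of a polynomial is the largest degree of a monomial
in it.

\begin{defn}
The sequence $a$ is a {\em label} if, for every circuit (\ref{form}),
the maximum of $\deg_a f_j+\om_j$ is attained for at least two values
of $j$. The {\em weight} of $a$ is the positive integer
\[
m(a)=\bigl[\,\Z^N+\Z a_1+\cdots+\Z a_d:\Z^N\,\bigr].
\]
We denote the set of labels by $\cL_k(u,v,w)$, and take this set to be
empty when (\ref{balanced}) fails.
\end{defn}

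It is enough to test $d$ circuits. Choose a $d\times(N+1)$ matrix whose
rows are a basis for the forms (\ref{form}), and let $\Delta_I$ be its
minor in the columns $I\subset\{0,\ldots,N\}$. When $\Delta_I\neq0$,
Cramer's rule puts (\ref{system}) in the form
\begin{equation}
\label{solved}
z_i=\sum_{j\notin I}C_{ij}\,z_j\quad(i\in I),\qquad\text{where}\quad
C_{ij}=\pm\frac{\Delta_{(I\smallsetminus i)\cup j}}{\Delta_I}.
\end{equation}
Each of these $d$ equations is a circuit.

\begin{prop}
\label{labels}
For linearly independent $a_1,\ldots,a_d\in\Gamma$, the following are
equivalent.
\begin{enumerate}
\item[(a)] The sequence $a$ is a label.
\item[(b)] There is an $I\subset\{1,\ldots,N\}$ with $\Delta_I\neq0$
such that
\[
\max_{j\notin I}\,(\deg_aC_{ij}+\om_j)=\om_i\qquad
\text{for all }i\in I.
\]
\item[(c)] There is a degree function on $\F$ with $\deg t_i=a_i$ and
$\deg z_j=\om_j$ for all $i$ and $j$.
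\end{enumerate}
When they hold, the degree function in {\rm(c)} is unique, and its
group of values is $\Z^N+\sum\Z a_i$. Each maximum in {\rm(b)} is
attained at a single index $j=\pi(i)$. If $E$ is the $d\times d$ matrix
whose rows are the exponents of the leading monomials of the
$C_{i,\pi(i)}$, then $m(a)=|\det E|$.
\end{prop}
\begin{proof}
A vanishing sum cannot have a unique term of highest degree, so (c)
implies (a).

Assume (a), and choose $I\subset\{0,\ldots,N\}$ so that
$\deg_a\Delta_I+\sum_{i\in I}\om_i$ is as large as possible. Then
$\deg_aC_{ij}+\om_j\leq\om_i$ for all $i\in I$ and $j\notin I$. Since
the equations (\ref{solved}) are circuits, for each $i$ there is a $j$
which gives equality. Exchanging $i$ for this $j$ produces another
maximizing set, so we may arrange that $0\notin I$. This proves (b).

Assume (b), and for each $i\in I$ choose an index $\pi(i)$ which
attains the maximum. Let $J=\{1,\ldots,N\}\smallsetminus I$. We have
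\begin{equation}
\label{Ea}
\om_i-\om_{\pi(i)}=\sum_{r=1}^dE_{ir}\,a_r\qquad(i\in I).
\end{equation}
The left hand sides of (\ref{Ea}), together with the $\om_j$ for
$j\in J$, form a basis of $\Z^N$. It follows that the $a_r$ and the
$\om_j$ for $j\in J$ are linearly independent. They generate the
lattice $\Z^N+\sum\Z a_r$, in which $\Z^N$ has index $|\det E|$. Their
independence also shows that the terms on the right of any one equation
(\ref{solved}) have distinct degrees, so $\pi(i)$ is unique.

By Lemma \ref{linear}, $\F$ is the field of rational functions in the
$t_r$ and the $z_j$ for $j\in J$. The degrees prescribed for these
variables are linearly independent, so they extend to exactly one
degree function on $\F$, and they generate its group of values.
Equation (\ref{solved}) then gives $\deg z_i=\om_i$ for $i\in I$. This
proves (c) and the remaining assertions.
\end{proof}

\begin{thm}[Rule for $k$-linear triples]
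\label{mainthm}
Let $G$ be $\Sp_{2n}$ or $\SO_{2n}$. For every $k$-linear triple
$(u,v,w)$, the set $\cL_k(u,v,w)$ is finite, and
\[
c_{u,v}^w=\sum_{a\in\cL_k(u,v,w)}m(a).
\]
\end{thm}
\begin{proof}
We may assume (\ref{balanced}). By Propositions \ref{indep} and
\ref{labels}, the labels are in bijection with the degree functions
$\F^*\to\Gamma$ such that $\deg z_j=\om_j$ for all $j$. Elements with
independent degrees are algebraically independent. Hence, if the $z_j$
are algebraically dependent, there are no labels, and $c_{u,v}^w=0$ by
Proposition \ref{degree}.

Otherwise $\F$ is an extension of $\C(z_1,\ldots,z_N)$ of degree
$c_{u,v}^w$. The conditions $\deg z_j=\om_j$ define a valuation on the
smaller field, with value group $\Z^N$ and residue field $\C$. Every
extension of it to $\F$ takes values in $\Q^N$, so the labels
correspond to all of these extensions. In residue characteristic zero,
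the degree of a finite field extension is the sum, over the extensions
of the valuation, of the ramification index times the residue degree
\cite[Ch.\ VI, \S 12]{ZS}. The residue degrees are $1$, because $\C$ is
algebraically closed. By Proposition \ref{labels}, the ramification
index for the label $a$ is $m(a)$.
\end{proof}

The proof shows what the weights count. Fix an extension of the degree
function to the algebraic closure of $\C(z_1,\ldots,z_N)$. For the
generic element $g$ of $U$, exactly $m(a)$ points of
$X_w\cap X^u\cap gX^v$ have parameters of degrees $a_1,\ldots,a_d$.

\begin{example}
Let $G=\Sp_4$, so that $(z_1,z_2,z_3,z_4)=(q_{11},q_{12},q_{22},b_{21})$.

(i) Take $k=1$, $u=s_0$, $v=s_1$, and $w=s_0s_1=(2,-1)$. Then
$M=\dot s_0R_1(t_1)$ and $M'=R_0(t_2)\dot s_1$, which gives
$p_2=t_1e_{-2}+e_1$ and $p_2'=t_2e_{-1}+e_1$. The system (\ref{system})
is
\[
z_1+t_2=0,\qquad t_2z_4+z_2-t_1=0.
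\]
The only label is $(\om_1+\om_4,\ \om_1)$. It has weight $1$, so
$c_{u,v}^w=1$.

(ii) Take $k=0$, $u=v=s_0$, and $w=s_1s_0=(-2,1)$. Then
$M=R_1(t_1)\dot s_0$ and $M'=R_1(t_2)\dot s_0$. We find
$p_2=t_1e_{-2}+e_{-1}$ and $p_1=-t_1e_1+e_2$, and similarly for $p_2'$
and $p_1'$. The system is
\[
z_4+(t_2-t_1)=0,\qquad t_1^2z_1-2t_1z_2+z_3=0.
\]
Since $\om_1+\om_3>2\om_2$, the highest terms of the second equation
must be the first and the last. The only label is
$((\om_3-\om_1)/2,\ \om_4)$. It has weight $2$, so $c_{u,v}^w=2$.
\end{example}

\subsection{}
Poincar\'e duality moves the condition on $w$ to one of the two
factors, and we obtain a rule for entire products.

\begin{thm}[Rule for separated descents]
\label{septhm}
Let $G$ be $\Sp_{2n}$ or $\SO_{2n}$. Suppose that $u$ has no descent at
any $i>k$ and that $v\in W^k$. Then
\begin{equation}
\label{product}
\s_u\,\s_v=\sum_{w\in W}\ \ \sum_{a\in\cL_k(w_0w,\,v,\,w_0u)}
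m(a)\,\s_w
\end{equation}
in $\HH^*(G/B,\Z)$. For $G=\Sp_{2n}$, the hypothesis on $u$ may be
weakened: it suffices that the positive entries among
$u(k+1),\ldots,u(n)$ occur in increasing order.
\end{thm}
\begin{proof}
We have
\[
c_{u,v}^w=\int_{G/B}\s_u\,\s_v\,\s_{w_0w}=c_{w_0w,\,v}^{w_0u}.
\]
If $u$ has no descent after $k$, then $w_0u$ has a descent at every
$i>k$, so all of its entries after position $k$ decrease. For
$\Sp_{2n}$ we have $w_0u=-u$, so the negative entries of $w_0u$
decrease exactly when the positive entries of $u$ increase. In both
cases the triple $(w_0w,v,w_0u)$ is $k$-linear, and Theorem
\ref{mainthm} applies.
\end{proof}

When $k=0$ there is no condition on $v$. Thus (\ref{product})
multiplies an arbitrary symplectic Schubert class by any $\s_u$ such
that the positive entries of $u$ increase.

\begin{remark}
In each entry of $M$ and $M'$, every variable has exponent $-1$, $0$,
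or $1$. After clearing denominators, the exponents which occur in the
minors $\Delta_I$, and hence the entries of $E$, are bounded by a
polynomial in $n$. By (\ref{Ea}), a label is determined by the triple
$(I,\pi,E)$, so it can be written with polynomially many bits. To test
it, one must find the leading monomials of polynomially many symbolic
determinants. This is the step for which we have no polynomial time
algorithm.
\end{remark}

\section{The Rule for $\SO_{2n+1}$ and for Isotropic Grassmannians}
\label{grass}

\subsection{}
The flag variety of $\SO_{2n+1}$ has Schubert classes $\tau_w$ indexed
by the Weyl group of $\Sp_{2n}$. Let $s(w)$ be the number of negative
entries of $w$. The linear map $\s_w\mapsto2^{s(w)}\tau_w$ is an
isomorphism between the rational cohomology rings of the two flag
varieties \cite{BH}. Therefore, under either of the symplectic
hypotheses of Theorem \ref{septhm}, we have
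\begin{equation}
\label{productB}
\tau_u\,\tau_v=\sum_{w\in W}\ \ \sum_{a\in\cL_k(w_0w,\,v,\,w_0u)}
2^{s(w)-s(u)-s(v)}\,m(a)\,\tau_w,
\end{equation}
where the labels are those for $\Sp_{2n}$.

\subsection{}
Let $X$ be a connected component of the variety of isotropic flags of
dimensions $d_1<\cdots<d_r$ in a symplectic or orthogonal vector space.
(If the space is even orthogonal and $d_r=n$, we take the component
where the last subspace lies in the family of
$\langle e_{-n},\ldots,e_{-1}\rangle$; the other component is
isomorphic to it.) Pullback identifies $\HH^*(X,\Z)$ with the span of
certain Schubert classes on the complete flag variety. For each $j$
there is a projection from $X$ to the Grassmannian of isotropic
subspaces of dimension $d_j$.

\begin{thm}[Littlewood--Richardson rule for isotropic Grassmannians]
\label{grassthm}
Formulas {\rm(\ref{product})} and {\rm(\ref{productB})} compute the
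product of any Schubert class on $X$ with any Schubert class pulled
back from the Grassmannian of isotropic subspaces of dimension $d_1$ or
$d_r$. In particular, they compute every product of two Schubert
classes on $\IG(n-k,2n)$, $\OG(n-k,2n+1)$, and $\OG(n-k,2n)$.
\end{thm}
\begin{proof}
An element which indexes a Schubert class on $X$ lies in $W^{n-d_r}$
and has no descent at any $i>n-d_1$. In particular, an element which
indexes a class on the Grassmannian of $d_j$-planes lies in $W^{n-d_j}$
and has no descent at any $i>n-d_j$. For $j=r$ we apply Theorem
\ref{septhm} with $k=n-d_r$, taking $v$ to be the Grassmannian element.
For $j=1$ we apply it with $k=n-d_1$, taking $u$ to be the Grassmannian
element.
\end{proof}

The theta polynomials of \cite{BKT5} and the eta polynomials of
\cite{BKT4} multiply like the Schubert classes on $\IG(n-k,2n)$ and
$\OG(n-k,2n)$, respectively, for $n$ large. Theorem \ref{grassthm} is
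therefore a positive rule for both families.

According to \cite{BKT1}, each three point, genus zero Gromov--Witten
invariant of degree $e$ on $\LG(n,2n)$ is either zero or a classical
intersection number of three explicit Schubert classes on
$\IG(n-e,2n)$. The same holds for $\OG(n,2n)$, with $\OG(n-2e,2n)$ as
the auxiliary Grassmannian. Hence Theorem \ref{grassthm} also gives a
positive rule for the quantum cohomology of the maximal isotropic
Grassmannians.

\end{document}
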